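\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsfonts,latexsym}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}{\medskip\noindent{\bf Proof :}\hspace{1em}}{\hfill$\Box$\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ones}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\rank}{\mathrm{rank}}

\title{Settling the Smoothed Complexity of\\ 2-Player Games of Fixed Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The rank of a bimatrix game $(A,B)$ is $\rank(A+B)$. In the worst case, small rank helps very little: finding a Nash
equilibrium (NE) is PPAD-hard at rank 3, and a game of rank 1 can have exponentially many NE. We show that both obstacles
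disappear under a small random perturbation that preserves the rank. Add Gaussian noise of standard deviation $\sigma$ to the
zero-sum part of a game with rank $k$ and $N$ strategies. Then the number of NE, the number of arithmetic operations needed to
list all of them exactly, and the number of pivots of the Lemke--Howson algorithm each have expectation at most
$(N/\sigma)^{O(k+1)}$. The same holds for the symmetric NE of a symmetric game.

We also show that the exponent must grow linearly with the rank. There are games of rank $k$ on which Lemke--Howson takes
$N^{\Omega(k)}$ pivots, for every missing label and every perturbation of a fixed inverse polynomial size. In particular, its
smoothed complexity on general games is superpolynomial, without any complexity assumption.
\end{abstract}

\section{Introduction}\label{sec.intro}

Finding a Nash equilibrium (NE) of a two-player game is PPAD-complete \cite{DGP,CDT}, and counting the NE is \#P-hard
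\cite{CS}. The classical method for finding one, the Lemke--Howson (LH) algorithm \cite{LH}, can take exponentially many pivots
\cite{SvS}. Two approaches have been taken to get around these facts. One restricts the game to be close to zero-sum, and the
other perturbs it at random. Each has run into a hardness theorem. In this paper we show that together they succeed.

We begin with what is known about the first approach. Kannan and Theobald \cite{KT} defined the {\em rank} of $(A,B)$ as
$\rank(A+B)$, so that zero-sum games have rank 0, and gave an approximation scheme for every fixed rank. Adsul et al.\
\cite{AGMS} found an exact NE of a rank-1 game in polynomial time. Mehta, Vazirani and Yazdanbod \cite{MVY} did the same for a
symmetric NE of a symmetric rank-1 game, and gave reasons to expect hardness at higher ranks. Mehta \cite{M} proved PPAD-hardness
from rank 3 on, and from rank 6 on for symmetric NE; hardness at rank 2 has been announced, see \cite{AGMSS}. Kannan and Theobald
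also asked whether a rank-1 game has only polynomially many NE. Von Stengel \cite{vS12} showed that it can have $2^n-1$.

The second approach is smoothed analysis, with which Spielman and Teng \cite{ST} explained the speed of the simplex method. They
conjectured that two-player NE can also be found in smoothed polynomial time \cite{ST06}. Chen, Deng and Teng \cite{CDT} showed
that this is false unless PPAD has randomized polynomial time algorithms, and Boodaghians et al.\ \cite{BBHR} extended the
hardness to noise of constant size. These reductions place no bound on the rank.

This leaves two questions. Are games of fixed rank hard only on fragile instances? And on which games does LH behave as well as
the simplex method? An approximation scheme answers neither: an approximate NE need not be close to an exact one, and it gives no
information on the number of NE or on the length of an LH path.

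We answer both questions. Take a game of rank $k$ with $N$ strategies in total and payoffs in $[-1,1]$. Give each strategy an
independent Gaussian bonus of standard deviation $\sigma\le 1$; this can be done without changing $A+B$. Then:
\begin{itemize}
\item the expected number of NE is at most $(1+2\sqrt N/\sigma)^k$ (Theorem \ref{thm.count});
\item for every missing label, LH makes at most $6N^{5/2}(25\sqrt N/\sigma)^{k+1}$ pivots in expectation (Theorem \ref{thm.LH});
\item all NE can be listed exactly with an expected $(N/\sigma)^{O(k+1)}$ arithmetic operations (Theorem \ref{thm.list}).
\end{itemize}
So at fixed rank one can also count the NE, decide uniqueness, and find the best NE in smoothed polynomial time. All three results
hold for the symmetric NE of symmetric games, and so cover the ranks left open in \cite{MVY}. They also hold, with larger
polynomials, when every entry of the zero-sum part is perturbed (Theorem \ref{thm.entry}).

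The dependence on $k$ cannot be avoided. We construct $n\times n$ games of rank at most $k$ on which LH makes at least
$(2\sqrt n/k)^{k/4}$ pivots, whichever label is missing and however the payoffs are perturbed by up to $10^{-5}n^{-5/2}$
(Theorem \ref{thm.lower}). For $\sigma=n^{-3}$ and $4\le k\le n^{1/4}$, the smoothed complexity of LH is therefore
$n^{\Theta(k)}$. For unrestricted rank the lower bound is $2^{\Omega(\sqrt n)}$. The superpolynomial smoothed lower bounds for LH
that we know of, those implied by \cite{CDT,BBHR}, are conditional.

The closest positive results are the following. Attias et al.\ \cite{ADDYZ} analyze a homotopy method under random costs on the
strategies; their bound applies to general games and is exponential in the number of strategies. Bach et al.\ \cite{BBHK} analyze
the simplex method with a random right-hand side and a fixed matrix. Kelner and Nikolova \cite{KN} give a smoothed analysis of
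low-rank quasi-concave minimization. At rank 1, all NE can be listed by following a parameterized linear program \cite{T,AGMSS},
but this takes exponential time in the worst case.

\subsection{New techniques}\label{sec.tech}

\noindent{\bf Counting equilibria:}
Each support is that of a NE for a polyhedral set of bonus vectors, so the expected number of NE is a sum of Gaussian integrals,
one per support. Formulas of this Kac--Rice type were evaluated for fully random games by McLennan and Berg \cite{MB}. For a
worst-case matrix we cannot evaluate even one term. Instead we compare the sum with that of a second problem, obtained by
reversing the sign of the positive eigenvalues of the symmetric part of the payoff matrix. The second problem is monotone, so its
polyhedra do not overlap, a fact that goes back to Minty \cite{Minty}. The reversal can only increase the Jacobians. It moves each
point by a bounded vector in one $k$-dimensional subspace, and the price of this is the integral of the upper envelope of a
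$k$-dimensional family of Gaussian densities. That integral, known as the Wills functional \cite{Vitale}, is exponential only in $k$.

\medskip\noindent{\bf Pivoting and listing:}
The LH path consists of NE of the games obtained by paying a varying bonus to the missing label \cite{HvdE,GPS}. A pivot occurs
when an unused strategy ties with a used one. We hand the varying bonus to a fictitious player whose payoff gradient is the
difference between these two payoffs. Pivots then become equilibria of a problem with one more positive eigenvalue, and the count
above applies. The same device handles several parameters. To list all NE we follow \cite{AGMS,MVY} in writing the game as a
skew-symmetric matrix plus a few parameters, and we show that only polynomially many supports occur over the whole parameter space.

\medskip\noindent{\bf Lower bound:}
A rank-1 coordination game has an equilibrium curve that folds back and forth many times as a parameter varies. We drive many such
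games by one parameter and nest their fold points, so that each fold of one game forces a complete traversal of the next. The
recursion resembles Murty's example \cite{Murty}, but needs only polynomial precision. A hide-and-seek game keeps the copies
equally weighted, as in \cite{DGP}. We handle all missing labels by duplication, an idea taken from \cite{GPS}.

\section{Preliminaries}\label{sec.prel}

We write $\|\cdot\|$ for the Euclidean norm and $\|\cdot\|_\infty$ for the largest absolute entry of a vector or matrix. For a
square matrix $G$, let $S(G)=(G+G^T)/2$, and let $\nu(G)$ be the number of positive eigenvalues of $S(G)$. A matrix $M$ is
{\em monotone} if $S(M)$ is positive semidefinite.

We treat two settings together. In both, the strategies $\{1,\dots,N\}$, $N\ge2$, are split into $r$ {\em sides}.
\begin{itemize}
\item For an $m\times n$ game $(A,B)$, let $r=2$, $N=m+n$ and
$G=\left[\begin{smallmatrix}0&A\\B^T&0\end{smallmatrix}\right]$.
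\item For the symmetric NE of an $n\times n$ game $(A,A^T)$, let $r=1$, $N=n$ and $G=A$.
\end{itemize}
In the first setting, the nonzero eigenvalues of $2S(G)$ are the nonzero singular values of $A+B$ and their negatives. Hence in
both settings a game of rank $k$ has $\nu(G)\le k$ and $\rank\,S(G)\le2k$.

Let $Z$ be the set of vectors $z\ge0$ that sum to 1 on each side. Given a {\em bonus vector} $q\in\R^N$, the payoff of strategy $i$
at $z$ is $(Gz+q)_i$. Strategy $i$ is a {\em best response} if its payoff is the largest on its side, and it is {\em used} if $z_i>0$.

\begin{definition}
A point $z\in Z$ is an equilibrium of $(G,q)$ if every used strategy is a best response. Equivalently,
$(Gz+q)^T(z'-z)\le0$ for all $z'\in Z$.
\end{definition}

For $q=0$ these are the NE in the first setting and the symmetric NE in the second. Bonuses do not take us out of the class of
rank-$k$ games. For $q=(q_1,q_2)$, the best responses in $(G,q)$ are those of
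\begin{equation}\label{eq.bonus}
(A+q_1\ones^T-\ones q_2^T,\ \ B-q_1\ones^T+\ones q_2^T),
\end{equation}
and in the symmetric setting they are those of $A+q\ones^T-\ones q^T$. Neither change affects $S(G)$.

\medskip\noindent{\bf Noise.}
Fix $0<\sigma\le1$ and a game with $\|G\|_\infty\le1$. In the {\em bonus model}, $q$ has independent centered Gaussian entries of
standard deviation $\sigma$. In the {\em entrywise model}, the game becomes $(A+E,B-E)$, where $E$ has such entries. In the
symmetric setting $A$ becomes $A+E$, where $E$ is skew-symmetric with such entries above the diagonal. As in \cite{ST}, we count
pivots or exact arithmetic operations. A Gaussian vector with any mean is {\em $\sigma$-smooth} if its covariance matrix is at
least $\sigma^2\Id$ in the semidefinite order.

A game is {\em nondegenerate} if no mixed strategy has more best responses than the size of its support.

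\begin{lemma}\label{lem.gen}
Fix $G$ and $D\in\R^{N\times d}$, and let $q$ have a density. Almost surely, $(G,q)$ is nondegenerate, and for all $\theta\in\R^d$
every equilibrium of $(G,q+D\theta)$ has at most $d$ unused best responses.
\end{lemma}
\begin{proof}
Suppose a mixed strategy with a given support of size $s$ has $s+1$ given best responses. Then the corresponding $s+1$ entries of
$q$ lie in a fixed affine subspace of dimension at most $s$. Next suppose an equilibrium of $(G,q+D\theta)$ has support $I$ and a
set $J$ of unused best responses. Then $q=w-Gz-D\theta$, where on each side $w$ is constant on $I\cup J$. This confines $q$ to a
fixed affine subspace of dimension at most $(N-|I|-|J|+r)+(|I|-r)+d$, which is less than $N$ if $|J|>d$. There are finitely many
cases, and each has probability zero.
\end{proof}

\noindent{\bf The LH algorithm.}
We recall the standard description for nondegenerate games; see \cite{vS07}. Let $G_+$ be the matrix of the game after the bonuses
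are absorbed and a constant is added to make all payoffs positive. A point of the polytope $\{\zeta\ge0: G_+\zeta\le\ones\}$ has
label $i$ if $\zeta_i=0$ or $(G_+\zeta)_i=1$. Given a {\em missing label} $\ell$, the algorithm starts at the origin and follows the
simple path of edges that have all labels other than $\ell$. It stops at the next vertex that has all labels. Each edge is one
pivot, and each intermediate vertex has some label $j\ne\ell$ for both reasons. The polytope has at most $4^N$ vertices.

After the first $r$ pivots, $\zeta$ is nonzero on each side. Normalizing each side turns the rest of the path into a curve in $Z$
with the following properties.
\begin{itemize}
\item[(L1)] It starts at a point with $z_\ell=1$ and ends at an equilibrium. At each of its points, every used strategy other than
$\ell$ is a best response.
\item[(L2)] It consists of straight segments, one per pivot.
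\item[(L3)] The endpoints of the segments are distinct, and each except the last has an unused best response $j\neq\ell$.
\end{itemize}

\section{The Expected Number of Equilibria}\label{sec.count}

Section \ref{sec.alg} needs the count for domains other than $Z$. So let $Y\subset\R^N$ be any nonempty polytope, let $G$ be any
$N\times N$ matrix, and define
\[
\Sol(Y,G,q)=\{z\in Y:\ (Gz+q)^T(z'-z)\le0\ \mbox{ for all } z'\in Y\}.
\]
Let $F$ be a nonempty face of $Y$, and let $T_F$ be the linear space parallel to it. Its normal cone $W_F$ consists of the vectors
$w$ for which every point of $F$ maximizes $w^Tz$ over $Y$. This is a full-dimensional cone in $T_F^\perp$. We write $F^\circ$ and
$W_F^\circ$ for the relative interiors. If $w\in W_F^\circ$, the set of maximizers is exactly $F$.

Let the columns of $V_F$ be an orthonormal basis of $T_F$. For a matrix $M$ put $\Delta_F(M)=|\det(V_F^TMV_F)|$, which is 1 if $F$
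is a vertex. Consider the affine map
\begin{equation}\label{eq.map}
\mathrm{aff}(F)\times T_F^\perp\to\R^N,\qquad (z,w)\mapsto w+Mz .
\end{equation}
With respect to $\R^N=T_F\oplus T_F^\perp$, its linear part is block triangular with diagonal blocks $V_F^TMV_F$ and $\Id$. So its
Jacobian is $\Delta_F(M)$.

\begin{lemma}\label{lem.KR}
If $q$ has density $\phi$, then
\[
\E\,|\Sol(Y,G,q)|=\sum_F\Delta_F(G)\int_{F\times W_F}\phi(w-Gz)\,dz\,dw .
\]
Moreover, almost surely no solution lies in $F^\circ$ for a face with $\Delta_F(G)=0$.
\end{lemma}
\begin{proof}
A point $z\in F^\circ$ is a solution iff $q=w-Gz$ for some $w\in W_F$. Take $M=-G$ in (\ref{eq.map}). If $\Delta_F(G)=0$, the
image of the map has measure zero. Otherwise the map is a bijection, so $F^\circ$ contains at most one solution. By a change of
variables, the probability that it contains one is the term of the sum indexed by $F$.
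\end{proof}

For a monotone matrix, a sum of this form is easy to bound.

\begin{lemma}\label{lem.pack}
If $M$ is monotone and $\psi\ge0$ is measurable, then
\[
\sum_F\Delta_F(M)\int_{F\times W_F}\psi(w+Mz)\,dz\,dw\ \le\ \int_{\R^N}\psi .
\]
\end{lemma}
\begin{proof}
Each term is the integral of $\psi$ over the image of $F^\circ\times W_F^\circ$ under (\ref{eq.map}). It suffices to show that
these images are disjoint. Let $(z,w)\in F^\circ\times W_F^\circ$ and $(z',w')\in F'^\circ\times W_{F'}^\circ$ have the same image.
Then
\[
w^T(z-z')+w'^T(z'-z)=-(z-z')^TM(z-z')\le0 .
\]
Both terms on the left are nonnegative, so both vanish. Hence $z'\in F$ and $z\in F'$. Since these points are relatively interior
to $F'$ and $F$ respectively, $F=F'$.
\end{proof}

The next lemma allows us to pass from $-G$ to a monotone matrix in every term at once.

\begin{lemma}\label{lem.det}
If $M_0$ is monotone and $P$ is symmetric positive semidefinite, then $\Delta_F(M_0-P)\le\Delta_F(M_0+P)$ for every face $F$.
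\end{lemma}
\begin{proof}
Both hypotheses are preserved by $X\mapsto V_F^TXV_F$, so it is enough to show $|\det(M_0-P)|\le|\det(M_0+P)|$. By continuity we
may assume that $P$ is positive definite. The matrix $P^{-1/2}M_0P^{-1/2}$ is monotone, so its eigenvalues $\lambda_i$ have
nonnegative real part. Therefore $|\lambda_i-1|\le|\lambda_i+1|$. The claim follows from
$\det(M_0\pm P)=\det P\cdot\prod_i(\lambda_i\pm1)$.
\end{proof}

\begin{lemma}\label{lem.main}
Suppose $\|S(G)z\|\le R$ for all $z\in Y$, and let $q$ be $\sigma$-smooth. Then
\[
\E\,|\Sol(Y,G,q)|\le(1+2R/\sigma)^{\nu(G)} .
\]
\end{lemma}
\begin{proof}
Write $q$ as a sum of two independent Gaussian vectors, the first with covariance $\sigma^2\Id$, and condition on the second. We
may thus assume that the density $\phi$ of $q$ has covariance exactly $\sigma^2\Id$.

Obtain $P$ from $S(G)$ by replacing its negative eigenvalues with zero. Then $P$ has rank $\nu=\nu(G)$, and $\|Pz\|\le R$ on $Y$.
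The matrix $M_0=P-G$ is monotone, and hence so is $M=M_0+P$. Since $-G=M_0-P$, Lemma \ref{lem.det} gives
$\Delta_F(G)\le\Delta_F(M)$.

Choose an orthonormal basis of the range of $P$, and let $H$ be the cube $[-2R,2R]^\nu$ in this basis. Define
$\psi(u)=\max_{g\in H}\phi(u-g)$. For $z\in Y$ we have $2Pz\in H$, so
\[
\phi(w-Gz)=\phi(w+Mz-2Pz)\le\psi(w+Mz).
\]
Lemmas \ref{lem.KR} and \ref{lem.pack} now give $\E\,|\Sol(Y,G,q)|\le\int\psi$.

Extend the basis to an orthonormal basis of $\R^N$. In these coordinates $\psi$ is a product of functions of one variable. Of
these, $N-\nu$ are Gaussian densities. Each of the other $\nu$ is a Gaussian density with a plateau of width $4R$ and height
$1/(\sqrt{2\pi}\sigma)$ inserted at its peak. Hence $\int\psi=(1+4R/(\sqrt{2\pi}\sigma))^\nu\le(1+2R/\sigma)^\nu$.
\end{proof}

For a game with $\|G\|_\infty\le1$ and $z\in Z$, every entry of $S(G)z$ lies in $[-1,1]$. Taking $Y=Z$ and $R=\sqrt N$ gives our
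first theorem.

\begin{theorem}\label{thm.count}
In the bonus model, a game of rank $k$ has at most $(1+2\sqrt N/\sigma)^k$ equilibria in expectation.
\end{theorem}

\section{Efficient Algorithms for Perturbed Rank-$k$ Games}\label{sec.alg}

Both of our algorithms move through a family of games $(G,q+D\theta)$, where $D\in\R^{N\times d}$ is fixed and $\theta$ ranges over
$\Theta=[-1,1]^d$. We first bound the number of places at which the support of an equilibrium can change.

\begin{definition}
A pair $(z,\theta)\in Z\times\Theta$ is a {\em breakpoint} if $z$ is an equilibrium of $(G,q+D\theta)$ and the number of unused
best responses is at least the number of coordinates of $\theta$ that lie in $(-1,1)$.
\end{definition}

\begin{lemma}\label{lem.break}
Let $\|G\|_\infty,\|D\|_\infty\le1$ and $\nu(G)\le k$, and let $q$ be $\sigma$-smooth. The expected number of breakpoints is at most
\[
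N^{2d}\,(1+c_d\sqrt N/\sigma)^{k+d},\qquad\mbox{where } c_d=4(d+2)(1+\sqrt d).
\]
\end{lemma}
\begin{proof}
We give each breakpoint a {\em type}. For each coordinate $l$ with $|\theta_l|=1$, the type records $\theta_l$. For every other $l$
it records an unused best response $j_l$, with the $j_l$ distinct, and a used strategy $i_l$ on the same side as $j_l$. There are
at most $(N(N-1)+2)^d\le N^{2d}$ types. Fix one, and let $J$ be the set of the $j_l$. Note that no $i_l$ lies in $J$. We absorb the
contribution of the coordinates with $|\theta_l|=1$ into the mean of $q$.

A breakpoint of this type has $z_j=0$ for $j\in J$. So we can encode it as one vector $\hat z\in\R^N$, by putting
$\hat z_{j_l}=\theta_l$ and $\hat z_i=z_i$ for $i\notin J$. This vector lies in the polytope $Y$ whose coordinates in $J$ range over
$[-1,1]$ and whose other coordinates are nonnegative and sum to 1 on each side. Obtain $G'$ from $G$ by replacing each column $j_l$
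with column $l$ of $D$. The vector of payoffs at the breakpoint is then $G'\hat z+q$.

Let $U=\Id-\sum_le_{j_l}e_{i_l}^T$. The vector $U(G'\hat z+q)$ equals the payoff vector outside $J$. It vanishes on $J$, because
$j_l$ and $i_l$ are both best responses. Hence
\[
\hat z\in\Sol(Y,UG',Uq).
\]

It remains to check the hypotheses of Lemma \ref{lem.main}. After the rows and columns in $J$ are deleted, $UG'$ and $G$ coincide.
By eigenvalue interlacing, $\nu(UG')\le k+d$. The entries of $UG'$ lie in $[-2,2]$, and points of $Y$ have $\ell_1$-norm at most
$d+2$, so we may take $R=2(d+2)\sqrt N$. Finally, $U^{-1}=\Id+\sum_le_{j_l}e_{i_l}^T$ has operator norm at most $1+\sqrt d$, so $Uq$
is $\sigma/(1+\sqrt d)$-smooth. Apply Lemma \ref{lem.main} and sum over the types.
\end{proof}

One parameter is enough to capture the LH path.

\begin{theorem}\label{thm.LH}
In the bonus model, for a game of rank $k$ and any missing label, the expected number of pivots of the LH algorithm is at most
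$6N^{5/2}(25\sqrt N/\sigma)^{k+1}$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem.gen}, the game is almost surely nondegenerate. The event $\|q\|_\infty>3\sqrt N$ has probability at most
$2Ne^{-9N/2}\le4^{-N}$, so it contributes at most 1 to the expectation. Suppose it does not occur.

Let $z$ be an endpoint of a segment of the LH curve, other than the last. Let $t$ be the amount by which the payoff of $\ell$ falls
short of the largest payoff on its side, so that $0\le t\le2+6\sqrt N$. By (L1), $z$ is an equilibrium of $(G,q+te_\ell)$, and by
(L3) it has an unused best response there.

Cover $[0,2+6\sqrt N]$ by at most $5\sqrt N$ fixed intervals of length 2. If $t$ lies in the interval with midpoint $t_0$, then
$(z,t-t_0)$ is a breakpoint of the family $(G,(q+t_0e_\ell)+\theta e_\ell)$. Since $c_1=24$, Lemma \ref{lem.break} bounds the
expected total number of these breakpoints by $5N^{5/2}(25\sqrt N/\sigma)^{k+1}$. The endpoints are distinct, and at most two pivots
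precede the curve. The theorem follows.
\end{proof}

\begin{remark}
Theorems \ref{thm.count} and \ref{thm.LH} use only that $\nu(G)\le k$. For symmetric NE they therefore hold at any rank, with $k$
the number of positive eigenvalues of $A+A^T$.
\end{remark}

Next we list all equilibria. Let $S=S(G)$ have rank $d\le2k$, and let $K=G-S$. Then $K$ is skew-symmetric and is the matrix of a
zero-sum game in the same setting. If $d=0$, the equilibrium is almost surely unique by Theorem \ref{thm.count}, and LH finds it. So
assume $d\ge1$.

Find by exhaustive search a $d\times d$ submatrix of $S$ with the largest absolute determinant. By Cramer's rule, every column of
$S$ is a combination, with coefficients in $[-1,1]$, of the $d$ columns of $S$ that meet this submatrix. Let $D$ consist of these
$d$ columns, multiplied by 2. Then for every $z\in Z$ there is a $\theta\in\Theta$ with $Sz=D\theta$. Consequently, every
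equilibrium of $(G,q)$ is an equilibrium of $(K,q+D\theta)$ for some $\theta\in\Theta$.

For a set $I$ of strategies that meets every side, define the polytope
\[
Q_I=\{(z,\theta)\in Z\times\Theta:\ z_i=0\mbox{ for } i\notin I,\mbox{ and all } i\in I\mbox{ are best responses in }(K,q+D\theta)\}.
\]
Let $\mathcal I=\{I:Q_I\ne\emptyset\}$. By the above, $\mathcal I$ contains the support of every equilibrium of $(G,q)$. The next two
lemmas show that $\mathcal I$ can be explored and that it is small.

\begin{lemma}\label{lem.conn}
Any two members of $\mathcal I$ are joined by a sequence of members in which consecutive sets differ in one element.
\end{lemma}
\begin{proof}
The union of the $Q_I$ is the set of pairs $(z,\theta)$ such that $z$ is an equilibrium of $(K,q+D\theta)$. It is compact. Each of
its fibers over $\Theta$ is nonempty and convex, since by (\ref{eq.bonus}) it is the set of equilibria of a zero-sum game. As
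$\Theta$ is connected, the union is connected. Hence any two nonempty polytopes $Q_I$ are joined by a chain in which consecutive
polytopes intersect. A point of $Q_I\cap Q_{I'}$ lies in $Q_{I''}$ whenever $I''$ is between $I$ and $I\cup I'$, or between $I'$ and
$I\cup I'$. So we can go from $I$ up to $I\cup I'$ and down to $I'$ one element at a time.
\end{proof}

\begin{lemma}\label{lem.size}
In the bonus model, $\E\,|\mathcal I|\le2^dN^{2d}(1+2c_d\sqrt N/\sigma)^d$.
\end{lemma}
\begin{proof}
Let $I\in\mathcal I$, and let $(z,\theta)$ be a vertex of $Q_I$. Let $I_0$ be the support of $z$ and $J$ its set of unused best
responses, so that $I_0\subseteq I\subseteq I_0\cup J$. Let $f$ be the number of coordinates of $\theta$ in $(-1,1)$.

Varying these $f$ coordinates, and varying $z$ within its support, gives $|I_0|-r+f$ degrees of freedom. Keeping the strategies of
$I_0\cup J$ tied on each side imposes $|I_0|+|J|-r$ linear equations. If $|J|<f$, we could move a little in two opposite directions
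inside $Q_I$, which is impossible at a vertex. So $(z,\theta)$ is a breakpoint of the family $(K,q+D\theta)$.

By Lemma \ref{lem.gen}, almost surely $|J|\le d$, so each breakpoint arises from at most $2^d$ sets $I$. Now apply Lemma
\ref{lem.break} to $K/2$, $D/2$ and $q/2$, using $\nu(K)=0$.
\end{proof}

\begin{theorem}\label{thm.list}
In the bonus model, all equilibria of a game of rank $k$ can be listed exactly with an expected $(N/\sigma)^{O(k+1)}$ arithmetic
operations.
\end{theorem}
\begin{proof}
Run LH on $(K,q)$. The support of its output is a member of $\mathcal I$. From there, find all of $\mathcal I$ by breadth-first
search, testing the at most $N$ neighbors of each member. This is correct by Lemma \ref{lem.conn}.

To test a set $I$, note that the ties within $I$ are $|I|-r$ linear equations in $|I|-r+d$ unknowns. Their coefficients are fixed
and their right-hand side has a density, so almost surely they are either inconsistent or independent. In the second case $Q_I$ is
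cut out of a $d$-dimensional affine space by $N+2d$ inequalities. It is nonempty iff it has a vertex, and trying every $d$ of the
inequalities decides this with $N^{O(d)}$ operations.

Finally, for each $I\in\mathcal I$, solve the square linear system stating that $z$ vanishes outside $I$, sums to 1 on each side,
and makes the strategies of $I$ tie on each side in $(G,q)$. Output the solution if it is unique and is an equilibrium with support
$I$. By the last statement of Lemma \ref{lem.KR}, almost surely no equilibrium is missed. The bound on the cost follows from Theorem
\ref{thm.LH}, Lemma \ref{lem.size} and $d\le\min(2k,N)$.
\end{proof}

This algorithm uses only $S$ and differences between payoffs on the same side. It can therefore be run directly on the perturbed
matrices (\ref{eq.bonus}), without knowing $q$, and it is unaffected by a rescaling of the game. This lets us pass to the second
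noise model.

\begin{theorem}\label{thm.entry}
In the entrywise model, for a game of rank $k$, the number of equilibria, the number of LH pivots for any missing label, and the
number of operations needed to list all equilibria each have expectation at most $(N/\sigma)^{O(k+1)}$.
\end{theorem}
\begin{proof}
Let $\mathcal L$ be the linear map $(q_1,q_2)\mapsto q_1\ones^T-\ones q_2^T$. In the symmetric setting, let it instead map $q$ to
the entries of $q\ones^T-\ones q^T$ above the diagonal. In both cases $\mathcal L$ has Euclidean operator norm at most $\sqrt N$, so
$\sigma^2\Id-(\sigma^2/N)\mathcal L\mathcal L^T$ is positive semidefinite. Hence $E$ is distributed as $E'+\mathcal Lq$, where $q$
is centered Gaussian with covariance $(\sigma^2/N)\Id$, and $E'$ is an independent centered Gaussian array whose entries have
variance at most 1.

Condition on $E'$, and divide all payoffs by $\Lambda=1+\|E'\|_\infty$. By (\ref{eq.bonus}) we are in the bonus model, for a game of
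rank $k$ and with standard deviation $\sigma/(\Lambda\sqrt N)$. So each of the three quantities has conditional expectation at most
$(N\Lambda/\sigma)^s$ for some integer $s=O(k+1)$ with $s\geq 2$. By Minkowski's inequality, $\E\,\Lambda^s\le(1+N^2\sqrt s)^s$.
This is $N^{O(k+1)}$, since $k\le N$.
\end{proof}

\section{The Exponent Must Grow with the Rank}\label{sec.lower}

Fix integers $h\ge1$ and $L\ge2$, and put
\[
\epsilon=\frac1{250h^2},\qquad \delta=\frac1{1000h^2},\qquad C=13000h^3L^2,\qquad
\alpha_b=\frac{h+1-b}{2h}\quad(1\le b\le h+1).
\]
We first define a game $(A_0,B_0)$. For both players, a strategy is a triple $(s,b,a)$, consisting of a {\em half} $s\in\{0,1\}$, an
index $b\in\{1,\dots,h\}$ and a {\em level} $a\in\{0,\dots,L\}$. The pair $(s,b)$ is its {\em block}. The payoffs when row $(s,b,a)$
meets column $(s',b',a')$ are as follows.
\[
\begin{array}{l|c|c}
 & A_0 & B_0\\ \hline
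\mbox{same block} & C+2aa'-a^2+a'^2+2a'/\alpha_b & -C+2aa'-a'^2+a^2-2a'/\alpha_b\\
\mbox{different halves} & -a'/(h\alpha_{b'}) & a'/(h\alpha_{b'})\\
\mbox{otherwise} & 0 & 0
\end{array}
\]
The sum $A_0+B_0$ is $4aa'$ inside each block and zero elsewhere, so the game has rank $2h$. Apart from the terms $\pm C$, every
payoff has absolute value at most $6hL^2$.

A strategy is an {\em $\epsilon$-best response} if its payoff is within $\epsilon$ of the largest. Call a pair $(x,y)$ of mixed
strategies {\em admissible} if all used columns, and all used rows in half 1, are $\epsilon$-best responses. Let $u_\beta$ and
$v_\beta$ be the probabilities that $x$ and $y$ give to block $\beta$, and let $\mu$ be the probability that $x$ gives to half 1.

\begin{lemma}\label{lem.mass}
If $(x,y)$ is admissible and $\mu\ge1/4$, then every block $\beta$ of half 1 satisfies $|u_\beta-\mu/h|\le\delta$ and
$u_\beta,v_\beta\ge1/(5h)$. If all used rows and columns are $\epsilon$-best responses, then $u_\beta,v_\beta\ge1/(2h)-\delta$ for
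every block, and so $\mu\ge0.499$.
\end{lemma}
\begin{proof}
Up to an error of $6hL^2$, a row in block $\beta$ earns $Cv_\beta$ and a column in block $\beta$ earns $-Cu_\beta$. Also
$(12hL^2+\epsilon)/C\le\delta$. Let $\beta$ be a block all of whose used rows are $\epsilon$-best responses. If $u_\beta>0$, then
$v_\beta\ge\max v-\delta\ge1/(2h)-\delta>0$. So some column of $\beta$ is used, and therefore $u_\beta\le\min u+\delta$. The last
inequality also holds when $u_\beta=0$.

Thus the values $u_\beta$ of all such blocks are within $\delta$ of one another, and hence of their average. That average is $\mu/h$
over half 1, and $1/(2h)$ over all blocks. Under either hypothesis these $u_\beta$ are positive, so the bound on $v_\beta$ applies.
\end{proof}

The parameter that drives the blocks of half 1 is $\xi=1/\mu-3$. Let $p_b$ be the mean level of $x$, conditioned on block $(1,b)$.
Put $\gamma_b=\alpha_b+1/(4h)$ and $f=1/(10h)$. Note that $\gamma_{b+1}=\alpha_b-1/(4h)$.

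\begin{lemma}\label{lem.fold}
Let $(x,y)$ be admissible with $\mu\ge1/4$, let $1\le b\le h$, and let $a\in\{0,\dots,L-1\}$.
\begin{itemize}
\item[(i)] If $\xi\ge\gamma_b$ then $p_b=L$. If $\xi\le-\gamma_b$ then $p_b=0$.
\item[(ii)] If $p_b=a+f$ then $\xi\ge\gamma_{b+1}$. If $p_b=a+1-f$ then $\xi\le-\gamma_{b+1}$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $u$ and $v$ be the probabilities of block $(1,b)$. Write $p=p_b$, and let $p'$ be the conditional mean level of $y$ in this
block. Put $\eta=1/(50h)$ and
\[
\tau=\frac1{\alpha_b}\left(\frac{1-\mu}{hu}-2\right).
\]
By Lemma \ref{lem.mass},
\begin{equation}\label{eq.tau}
|\alpha_b\tau-\xi|=(1-\mu)\frac{|\mu-hu|}{hu\mu}\le20h\delta=\eta .
\end{equation}

Up to terms that do not depend on the level $t$, row $(1,b,t)$ earns $-v(t-p')^2$ and column $(1,b,t)$ earns $-u(t-p-\tau/2)^2$.
Call $p'$ the {\em target} of the row player and $p+\tau/2$ the target of the column player. We have
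$\epsilon/u,\ \epsilon/v\le\eta$. Comparing a used level $t$ with its two neighbors shows that the target $c$ of that player satisfies
\begin{equation}\label{eq.target}
c\le t+\frac{1+\eta}2\ \mbox{ unless } t=L,\qquad\qquad c\ge t-\frac{1+\eta}2\ \mbox{ unless } t=0 .
\end{equation}
So a player who uses more than one level uses exactly two adjacent levels, and the target is then within $\eta/2$ of their midpoint.

Suppose $p=a+g$ with $0<g<1$. Then the row player uses levels $a$ and $a+1$, so $p'$ is within $\eta/2$ of $a+1/2$. It follows that
the column player also uses levels $a$ and $a+1$, so $p+\tau/2$ is within $\eta/2$ of $a+1/2$. That is,
\begin{equation}\label{eq.branch}
|\tau-(1-2g)|\le\eta .
\end{equation}
For $g=f$, we combine (\ref{eq.tau}), (\ref{eq.branch}) and $\alpha_b\le1/2$ to get $\xi\ge\alpha_b-f-3\eta/2\ge\gamma_{b+1}$. For
$g=1-f$ we get $\xi\le-\gamma_{b+1}$ in the same way. This proves (ii).

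For (i), let $\xi\ge\gamma_b$. Then $\tau>1+\eta$ by (\ref{eq.tau}). So $p$ is an integer by (\ref{eq.branch}), and the row player
uses level $p$ only. Suppose $p<L$. The target of the column player exceeds $p+(1+\eta)/2$, so by (\ref{eq.target}) that player uses
only levels above $p$. Then $p'\ge p+1$, which contradicts (\ref{eq.target}) for the row player. Hence $p=L$. The case
$\xi\le-\gamma_b$ is symmetric.
\end{proof}

We now show that the folds multiply.

\begin{lemma}\label{lem.swing}
Consider a curve of admissible pairs, made of straight segments, that starts with $\mu=0$ and ends with $\mu\ge0.499$. It has at
least $(2L-1)^h$ segments.
\end{lemma}
\begin{proof}
Discard the part of the curve before the last time at which $\mu=1/4$. On the rest $\mu\ge1/4$, so $\xi$ and all $p_b$ are
continuous. Call a time interval a {\em $b$-swing} if $\xi\ge\gamma_b$ at one end and $\xi\le-\gamma_b$ at the other. The remaining
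curve is a 1-swing, because $\xi$ starts at 1 and ends below $-0.99$, while $\gamma_1\le3/4$.

Let $b\le h$. By Lemma \ref{lem.fold}(i), during a $b$-swing $p_b$ moves from $0$ to $L$ or from $L$ to $0$. So it takes the $2L$
values $f,\ 1-f,\ 1+f,\ 2-f,\ \dots,\ L-f$ at a monotone sequence of times. By Lemma \ref{lem.fold}(ii), at these times $\xi$ is
alternately at least $\gamma_{b+1}$ and at most $-\gamma_{b+1}$. Hence every $b$-swing contains $2L-1$ many $(b+1)$-swings with
disjoint interiors.

By induction there are $(2L-1)^h$ many $(h+1)$-swings with disjoint interiors. Since $\gamma_{h+1}>0$, we can pick an interior time
with $\xi=0$ in each of them. Between any two of these times there is a time with $\xi\ne0$. As $\mu$ is affine on each segment, no
two of them lie on the same segment.
\end{proof}

To deal with the labels of both players, we apply the symmetrization of Brown and von Neumann \cite{BvN}. Each player chooses a pair
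$(i,j)$, consisting of a row and a column of $(A_0,B_0)$, and
\begin{equation}\label{eq.hard}
A_{(i,j),(i',j')}=\frac{(A_0)_{ij'}+(B_0)_{i'j}}{4C},\qquad B=A^T .
\end{equation}
This is an $n\times n$ game with $n=4h^2(L+1)^2$ and payoffs in $[-1,1]$. The matrix $A+B$ is a sum of two matrices of rank $2h$.

\begin{theorem}\label{thm.lower}
Let $k=4h$ and $n=4h^2(L+1)^2$. The game (\ref{eq.hard}) has rank at most $k$. On every nondegenerate bimatrix game whose payoffs
differ from its payoffs by at most $10^{-5}n^{-5/2}$, and for every missing label, the LH algorithm makes at least
\[
(2L-1)^h\ \ge\ (2\sqrt n/k)^{k/4}
\]
pivots.
\end{theorem}
\begin{proof}
By the symmetry between the players and between the halves, we may assume that the missing label is a strategy $(i_0,j_0)$ of the
first player, with $i_0$ in half 0. Along the LH curve, let $x$ be the distribution of the row chosen by the first player, and let
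$y$ be the distribution of the column chosen by the second. By (L2), the pair $(x,y)$ moves along straight segments, one per pivot.

Since $L\ge2$, we have $n^{5/2}\ge864h^5L^2$, and so $10^{-5}n^{-5/2}\le\epsilon/(8C)$. A best response in the perturbed game is
therefore an $\epsilon/(4C)$-best response in (\ref{eq.hard}). The payoffs in (\ref{eq.hard}) are additive in the two components of
a strategy, so each component is an $\epsilon$-best response in $(A_0,B_0)$.

By (L1), the pair $(x,y)$ is thus admissible throughout, and $\mu=0$ at the start. At the end all used rows and columns are
$\epsilon$-best responses, so $\mu\ge0.499$ by Lemma \ref{lem.mass}. Lemma \ref{lem.swing} gives $(2L-1)^h$ pivots, and
$2L-1\ge L+1=2\sqrt n/k$.
\end{proof}

For $\sigma\le n^{-3}$, Gaussian noise stays within the permitted size with probability $1-o(1)$. This is so in both of our models,
and also when $A$ and $B$ are perturbed independently as in \cite{CDT}. For $k\le n^{1/4}$ the bound is at least $n^{k/16}$, which
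matches Theorems \ref{thm.LH} and \ref{thm.entry} up to a constant factor in the exponent. Taking $L=2$ gives $3^{\sqrt n/6}$ pivots
when the rank is unrestricted.

\begin{remark}
The exponent in Theorems \ref{thm.count} and \ref{thm.list} must also grow linearly. Delete from $(A_0,B_0)$ all terms that involve
some $\alpha_b$. The resulting game has rank $k=2h$ and $n=k(L+1)$ strategies per player. Perturb its payoffs by at most
$\epsilon/2$. Choose one level in each block, and take a NE of the game in which both players are restricted to the chosen levels.
By the proof of Lemma \ref{lem.mass}, both players give every block probability at least $1/(5h)$. Switching to another level in a
block then loses at least $1/(5h)-\epsilon>0$, so this is a NE of the whole perturbed game. Hence there are at least $(n/k)^k$ NE.
\end{remark}

\section{Discussion}\label{sec.discussion}

Our upper bounds require noise that preserves the rank, since independent noise on $A$ and $B$ produces a game of full rank. We have
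not optimized the polynomials. Theorem \ref{thm.lower} concerns the LH algorithm only, and it remains open whether some other
algorithm finds one NE in smoothed time $f(k)\cdot\mathrm{poly}(N,1/\sigma)$.

A second question concerns the non-symmetric NE of a symmetric game, whose existence is NP-complete to decide \cite{MVY}. Our
results give all NE when the two players receive independent bonuses, and all symmetric NE when the noise preserves the symmetry.
They do not give the non-symmetric NE in the latter case, because the pair of bonus vectors then has no density. We do not know
whether these can also be listed in smoothed polynomial time at fixed rank.

\end{document}
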